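# Bandit Superprocesses Are PSPACE-Hard to Approximate

Claude

*Autonomous unpublished manuscript*

**Abstract.** A bandit superprocess consists of independent Markov decision processes (MDPs), one of which is advanced at each step. Selection with costly information is its Pandora's box version. We prove that estimating the optimal value of either problem within an absolute constant is PSPACE-hard. This holds even when all information is free and only one alternative is selected. The minimization version is PSPACE-hard to approximate within a factor $2^{N^{1-\eta}}$, for every $\eta>0$, where $N$ is the input length. We also determine how many stages of inspection make maximization hard. With values in $[0,1]$, there is an additive approximation scheme for MDPs of depth at most $c\log^*N$ when $c<1/2$. Under the Exponential Time Hypothesis (ETH), there is none when $c>1/2$.

## 1. Introduction

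### 1.1 The problems

An *arm* is a finite acyclic MDP with a start state. Each action has a nonnegative cost and leads to a random next state. Each terminal state has a nonnegative value. Given several independent arms, a policy repeatedly takes an action in one arm and observes the outcome. The other arms do not move. The policy finally selects one arm that is at a terminal state.

- **Max-Selection:** maximize the expected selected value minus costs. Selecting nothing is allowed.
- **Min-Selection:** minimize the expected selected value plus costs.

These are the single-selection cases of Costly Information Combinatorial Selection (CICS), due to Chawla, Christou, Harlev and Scully [CCHS].

In the classical **discounted bandit superprocess** of Nash [N], arms may have cycles and actions earn rewards $r_t$. One arm is played at each step, and the objective is $(1-\beta)\,\mathbb E\sum_{t\ge0}\beta^tr_t$, with $\beta$ part of the input.

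All data are explicit rational numbers. We write $N$ for the input length and OPT for the value of the best adaptive policy. The *depth* of an arm is the largest number of actions on a trajectory.

An arm is *free* if all its costs are zero. With free arms, some optimal policy is deterministic, runs every arm to termination, and selects the best value.

An arm is *fair* if its terminal values extend to a function $v$ on all states, the *mean*, such that $\mathbb E\,v(s')=v(s)$ for every action at $s$. After scaling, $v$ is the posterior probability of a hidden binary quality. Fair arms therefore satisfy the Bayesian consistency condition in [CCHS].

### 1.2 Previous results

If every state has only one action, index policies are optimal [Gi, We, DTW]. They fail for general MDPs [Gl], although Whittle [Wh] gave a sufficient condition for their optimality.

For maximization with arbitrary arms and a matroid constraint, Bowers, Lindgren and Waggoner [BLW] obtained ratio $1/2-\varepsilon$. Chawla, Christou and Dang [CCD] improved this to $1-1/e$. For minimization, [CCHS] give guarantees for particular families of arms, and [CCD] note that their method does not apply.

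Pandora's box with nonobligatory inspection is a special case of Max-Selection. It is NP-hard [FLL], but it has a polynomial-time approximation scheme (PTAS) [FLL, BC]. A recent preprint gives a PTAS for its multi-selection version [MS]. To my knowledge, no previous result excluded a PTAS for any of the three problems above, or showed that solving them exactly is PSPACE-hard.

*Restless* bandits are PSPACE-hard [PT], but their idle arms move, which gives all arms a common clock. Online stochastic matching is PSPACE-hard to approximate [PPSW], but its arrival order is imposed on the policy. A superprocess has neither feature.

### 1.3 New results

**Theorem 1.** There is an absolute constant $\varepsilon_0>0$ such that estimating OPT within $\pm\varepsilon_0$ is PSPACE-hard for:

(a) Max-Selection, even with free and fair arms, at most two actions per state, and values from a fixed finite subset of $[0,1]$;

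(b) discounted bandit superprocesses with rewards in $[0,1]$.

Moreover, unless $\mathsf{PSPACE}=\mathsf{MA}$, these problems do not always have $\varepsilon_0$-optimal policies computed by polynomial-size circuits.

Since $\mathrm{OPT}\le1$, there is no PTAS unless $\mathsf P=\mathsf{PSPACE}$. Some constant-factor loss, as in [BLW, CCD], is thus unavoidable. The last statement excludes every efficiently executable index rule, even one found with unlimited preprocessing.

**Theorem 2.** For every constant $\eta>0$, approximating OPT for Min-Selection within a factor $2^{N^{1-\eta}}$ is PSPACE-hard, even with free and fair arms.

So in the minimization setting of [CCHS], assumptions on the arms are necessary for any useful efficient guarantee.

**Theorem 3.** Consider Max-Selection with values in $[0,1]$ and arms of depth at most $H$.

(a) OPT can be estimated within $\pm\varepsilon$ in time $f(H,\varepsilon)\,\mathrm{poly}(N)$. Here $f$ is a tower of $2H+O(1)$ exponentials applied to $(2/\varepsilon)^{O(H)}$. For fixed $\varepsilon$ and $c<1/2$, this time is polynomial whenever $H\le c\log^*N$.

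(b) Under ETH, for some constant $\varepsilon>0$, no polynomial-time algorithm achieves error $\varepsilon$ for $H=\frac12\log^*N+O(1)$.

### 1.4 Approach

Free arms interact only through the maximum of their values. We show that this is enough for two arms to test whether they hold the same label. The test has a constant payoff gap however many labels there are, and it is sound under every interleaving. We then use rare random equality tests to make any near-optimal policy keep most arms synchronized with one leader arm.

The test combines two classical tools, polynomial fingerprints and the quadratic scoring rule. Checking clauses of a stochastic formula through rare events appears in [PPSW]. Widely separated values were used in [GGM] to prove hardness for a nonadaptive minimum problem. The algorithm builds on the rounding and Poisson approximation ideas of [LY, FLX].

Besides the PSPACE-completeness of quantified Boolean formulas, we use two known hardness results.

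A *stochastic 3CNF formula* $\varphi$ has variables $x_1,\dots,x_n$ that are set in order. Each is designated to be set either by a player or by a fair coin. Let $\mathrm{unsat}(\varphi)$ be the minimum expected fraction of violated clauses.

**Fact A** [CFLS]. There is $\gamma_0>0$ such that, given $\varphi$ and a rational $u$, it is PSPACE-hard to distinguish $\mathrm{unsat}(\varphi)\le u$ from $\mathrm{unsat}(\varphi)\ge u+\gamma_0$.

In a *free game*, two noncommunicating players receive independent uniform questions $i,j$ and give answers $\alpha,z$. They win if an explicitly given Boolean predicate $V(i,j,\alpha,z)$ holds.

**Fact B** [AIM]. There are $\gamma_1>0$ and a $2^{\tilde O(\sqrt n)}$-time reduction from size-$n$ 3SAT instances to free games. The game has value $1$ if the instance is satisfiable, and at most $1-\gamma_1$ otherwise.

## 2. Two arms can test equality

Put $\theta=161/288$.

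**Lemma 4.** For every $\zeta>0$ there are a rational $\sigma\in(0,1)$ and a finite set $\Gamma\subset[0,1]$ with the following property. Given a finite set $\Lambda$, we can construct in time $\mathrm{poly}(|\Lambda|)$ two free and fair MDPs $A,B$, with values in $\Gamma$ and depth at most $\frac12\log^*|\Lambda|+O(1)$.

The MDP $A$ has an entry state for each $a\in\Lambda$, and all its states have mean $1/3$. The MDP $B$ has an entry state for each $b\in\Lambda\cup\{\bot\}$, and all its states have mean $1/2$. (Terminal states are excepted in both cases.) Let $X,Y$ be their terminal values.

(i) If $b=a$, some policy attains $\mathbb E\max(X,Y)=\theta$. If $b=\bot$, some policy attains $\theta-\sigma$.

(ii) Suppose both MDPs are run to termination in any adaptive order. The labels may also be chosen adaptively, so one may depend on earlier moves of the other MDP. Then
$$\mathbb E\max(X,Y)\le\theta-\sigma\Pr[b=\bot]-4\sigma\Pr[b\notin\{a,\bot\}]+4\sigma\zeta .$$

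*Proof.* The MDPs first compress their labels to constant length. They then turn the compressed labels into values.

**Compression.** Let $d^*=\max(64,\lceil2/\zeta\rceil)$ and $d_0=\max(1,\lceil\log_2|\Lambda|\rceil)$. Given $d_\ell$, choose a prime $p_\ell\in[d_\ell^2,2d_\ell^2]$ and put $d_{\ell+1}=2\lceil\log_2p_\ell\rceil$. Stop at the first $L$ with $d_L<d^*$. For $\ell<L$,
$$d_{\ell+1}\le4+4\log_2d_\ell\le d_\ell/2 .$$
Hence $L\le\log^*|\Lambda|+O(1)$ and $\sum_{\ell<L}1/d_\ell\le2/d^*\le\zeta$.

A *level-$\ell$ register* is a pair $(k,w)\in\mathbb F_{p_\ell}\times\{0,1\}^{d_\ell}$. We identify it with the polynomial
$$P(z)=k+\sum_{j=1}^{d_\ell}w_jz^j .$$
Write labels in $\Lambda$ as $d_0$-bit strings. When entered at such a label, each MDP makes moves $0,\dots,L$.

- Move $0$ has a parameter $k\in\mathbb F_{p_0}$. It replaces the label $w$ by the register $(k,w)$.
- Move $\ell\ge1$ has a parameter $(r,k)\in\mathbb F_{p_{\ell-1}}\times\mathbb F_{p_\ell}$. It replaces the register $P$ by $(k,w)$, where $w$ is the binary encoding of the pair $(r,P(r))$.

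In $A$, odd moves have uniformly random parameters, and the policy chooses the parameters of even moves. In $B$ it is the other way around.

We claim that under every policy,
$$\Pr[\,b\notin\{a,\bot\}\text{ and the two level-}L\text{ registers are equal}\,]\le\zeta.\tag{1}$$

On this event the level-$0$ registers differ. So for some $\ell\ge1$, the registers differ at level $\ell-1$ and agree at level $\ell$. Fix $\ell$. Call the MDP whose move $\ell$ is random the *challenger*, and the other the *responder*. The responder's move $\ell-1$ is random.

Let $P,P'$ be the level-$(\ell-1)$ registers of the challenger and the responder. Let $r$ be the point drawn in the challenger's move $\ell$. The event requires $P\ne P'$ and $P(r)=P'(r)$. Condition on the history just before the *later* of these two random moves.

- If the challenger moves later, then $P,P'$ are fixed and $r$ is uniform. The probability is at most $d_{\ell-1}/p_{\ell-1}$.
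- If the responder moves later, then $r$ and $P(r)$ are fixed. The constant term of $P'$ is uniform and independent of its other coefficients. The probability is at most $1/p_{\ell-1}$.

Both bounds are at most $1/d_{\ell-1}$. Summing over $\ell$ proves (1).

**Values.** There are at most $Q=2(d^*)^22^{d^*}$ level-$L$ registers. Number them with distinct indices $i\in[Q]$, and put $t_i=1+i/Q$. From register $i$, the last step of $A$ draws
$$X=\begin{cases}\dfrac13-\dfrac1{12t_i}&\text{with probability }\dfrac{t_i^2}{1+t_i^2},\\[2ex]\dfrac13+\dfrac{t_i}{12}&\text{with probability }\dfrac1{1+t_i^2}.\end{cases}$$
For every $i$, this distribution has mean $1/3$ and variance $1/144$. Call its support $S_i$. The sets $S_i$ are disjoint subsets of $[1/4,1/2]$. Any two points of their union are at least $2\Delta$ apart, where $\Delta=1/(96Q)$. Put $\sigma=\Delta^2/2$.

From register $i$, the last step of $B$ lets the policy choose $x\in S_i$ and then draws
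$$Y=\begin{cases}x/2&\text{with probability }x,\\(1+x)/2&\text{with probability }1-x.\end{cases}$$
This has mean $1/2$. When entered at $\bot$, the MDP $B$ makes only this last step, and the available choices are $x=s-\Delta$ for $s\in\bigcup_iS_i$.

Let $J$ indicate the lower outcome of $Y$. Since $x/2\le X\le(1+x)/2$,
$$\max(X,Y)=JX+(1-J)(1+x)/2 .$$
We may replace $J$ by $x$ when taking expectations. If $X$ is drawn before $J$, this holds because $J$ has conditional mean $x$. If $X$ is drawn after $J$, we first use the fact that $X$ has conditional mean $1/3$ whatever the policy does. Therefore every policy satisfies
$$\mathbb E\max(X,Y)=\mathbb E\Big[xX+\frac{1-x^2}2\Big]=\frac{1+\mathbb EX^2}2-\frac{\mathbb E(X-x)^2}2=\theta-\frac{\mathbb E(X-x)^2}2.\tag{2}$$

If $b=\bot$, then $|X-x|\ge\Delta$. If the level-$L$ registers differ, then $|X-x|\ge2\Delta$. Together with (1) and (2), this proves (ii).

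For (i) with $b=a$, at each level play the random move first and copy its parameter into the other MDP. Then draw $X$ and choose $x=X$. With $b=\bot$, run $A$ first and choose $x=X-\Delta$.

Finally, merge each controlled compression move with the following random compression move into one action. This only restricts the possible interleavings, and the policies in (i) remain available. The depth becomes $L/2+O(1)$. ∎

## 3. Hardness of maximization

### 3.1 Forcing synchronization

An *audit system* consists of a leader and several followers.

- The *leader* is a finite acyclic MDP without costs or values. It has a state set $\Lambda$ and starts at a root.
- A *follower* is a layered directed graph with a source. Every path from the source extends to the last layer. Each edge is labelled by a state in $\Lambda$.
- Every label is *unpredictable*: from any other state, the leader reaches it with probability at most $1/2$ under every policy.

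A *slot* is a pair consisting of a follower and one of its layers of edges. Let $D$ be the number of slots.

A *schedule* adaptively interleaves leader actions and follower edges until all followers reach their last layers. The leader need not finish. A traversed edge is a *fault* if the leader is not at that edge's label at that moment. Let $\mathrm{err}$ be the minimum expected number of faults, divided by $D$. Randomizing the schedule does not lower this minimum.

**Lemma 5.** For every rational $\gamma\in(0,1]$ there are $c_0>0$ and a polynomial-time map from audit systems to free and fair Max-Selection instances. The map also outputs rationals $\Theta$ and $c\ge c_0$ such that
$$\Theta-c\cdot\mathrm{err}\ \le\ \mathrm{OPT}\ \le\ \Theta-c\cdot\mathrm{err}+c\gamma .$$
The values lie in a finite subset of $[0,1]$ that depends only on $\gamma$. The depth exceeds that of the system by at most $\frac12\log^*|\Lambda|+O(1)$.

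*Proof.* Apply Lemma 4 with $\zeta=\gamma/8$. Put $\lambda=\sigma\gamma/2$ and $p=\lambda/D$.

The leader becomes an arm by adding, at every state $a$, an *exit* action that enters $A$ at label $a$.

Each follower becomes an arm with its own copy of $B$. Each edge gives two actions, *claim* and *abstain*. Under either action, the arm moves to the head of the edge with probability $1-p$. With probability $p$ it is *called*. A called arm enters $B$ at the edge's label if it claimed, and at $\bot$ if it abstained. Nodes in the last layer are terminal and have value $0$.

These arms are fair. Leader states have mean $1/3$, and a follower node with $j$ steps left has mean $(1-(1-p)^j)/2$.

Sample in advance one hidden Bernoulli($p$) coin per slot to decide whether that slot causes a call. Consider any policy that runs all arms and selects the best. Let $\mathbb P_0$ be its law conditioned on all coins failing. Let $\mathbb P_e$ be its law conditioned on only the coin of slot $e$ succeeding. Neither conditioning changes the transition laws of the leader, $A$ or $B$. The laws $\mathbb P_0$ and $\mathbb P_e$ agree up to and including the choice of action at slot $e$.

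Under $\mathbb P_0$, the expected payoff is $1/3$. Under $\mathbb P_e$, the payoff is $\max(X,Y)$, where $Y$ belongs to the called follower. At least two coins succeed with probability at most $\lambda^2/2$. So the value of the policy is
$$\frac{(1-p)^D}3+p(1-p)^{D-1}\sum_e\mathbb E_e\max(X,Y)+\xi,\qquad 0\le\xi\le\lambda^2/2.\tag{3}$$
Define
$$\Theta=\frac{(1-p)^D}3+\lambda(1-p)^{D-1}\theta,\qquad c=\lambda(1-p)^{D-1}\sigma .$$
Then $c\ge c_0:=\lambda\sigma/2$.

*Lower bound.* Follow an optimal schedule, abstaining on faults and claiming otherwise. At the first call, exit the leader and use Lemma 4(i). Then $\mathbb E_e\max(X,Y)=\theta-\sigma\,\mathbb P_0[e\text{ is a fault}]$. By (3), the value is at least $\Theta-c\cdot\mathrm{err}$.

*Upper bound.* Under $\mathbb P_0$, any policy defines a randomized schedule. After an exit, regard the leader as staying at its exit state, and regard the moves of $A$ as private randomness. Hence $\sum_e\mathbb P_0[e\text{ is a fault}]\ge D\cdot\mathrm{err}$.

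Now work under $\mathbb P_e$, and suppose slot $e$ is a fault. If the policy abstains, then $b=\bot$. If it claims, the leader is at, or has exited from, a state other than $b$. By unpredictability, its exit label $a$ differs from $b$ with conditional probability at least $1/2$. Lemma 4(ii) gives
$$\mathbb E_e\max(X,Y)\le\theta-\sigma\,\mathbb P_0[e\text{ is a fault}]+4\sigma\zeta .$$
By (3), the value is at most $\Theta-c\cdot\mathrm{err}+4c\zeta+\lambda^2/2$. Each of the last two terms is at most $c\gamma/2$. ∎

### 3.2 Proof of Theorem 1

Let $\varphi$ be a stochastic 3CNF formula. Repeat literals if necessary so that each clause has exactly three.

The leader has a root and states $(t,x,\rho)\in[n]\times\{0,1\}^2$. In round $t$ it sets $x_t$, by choice or by a coin as $\varphi$ prescribes. It also draws a fresh uniform bit $\rho$, and it moves to $(t,x_t,\rho)$. It forgets earlier variables. The fresh bit makes each of these states unpredictable.

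There is one follower for each clause. Let $t_1\le t_2\le t_3$ be the indices of the clause's variables. The follower's paths are labelled
$$(t_1,y_1,\rho_1),\quad(t_2,y_2,\rho_2),\quad(t_3,y_3,\rho_3),$$
over all choices of bits for which at least one $y_j$ satisfies the $j$th literal. Arrange these paths as a prefix tree.

We claim that $\mathrm{err}=\mathrm{unsat}(\varphi)/3$.

For one inequality, let the leader follow an optimal strategy for $\varphi$. Play each slot just after the round of its variable, using the edge labelled by the leader's current state whenever that edge exists. It is missing only at the third slot of a violated clause.

Conversely, any schedule defines a strategy for $\varphi$: simulate the bits $\rho$ privately, and continue arbitrarily if the leader stops early. A follower without faults has reported the true values of its variables, so its clause is satisfied. This proves the claim.

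Apply Lemma 5 with a rational $\gamma\le\gamma_0/6$, and put $\tau=\Theta-cu/3$. By Fact A, it is PSPACE-hard to distinguish
$$\mathrm{OPT}\ge\tau\qquad\text{from}\qquad\mathrm{OPT}\le\tau-4\varepsilon_0,\tag{4}$$
where $\varepsilon_0\le c_0\gamma_0/24$ is a positive rational constant. Replacing each choice by a binary tree of free deterministic steps does not change OPT. This proves (a).

For (b), make each terminal state absorbing, with reward equal to its value each time it is played. All other rewards are zero. Let $R$ be the total number of states and put $\beta=1-\varepsilon_0/R$.

Some optimal discounted policy is stationary and deterministic. Once it plays an absorbing state, the joint state stops changing, so it plays that state forever. It is therefore a selection policy. Any selection policy makes at most $R$ moves before selecting, and $\beta^R\ge1-\varepsilon_0$. So the discounted optimum lies in $[\mathrm{OPT}-\varepsilon_0,\mathrm{OPT}]$. A gap of $3\varepsilon_0$ remains in (4), which proves (b).

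Finally, suppose $\varepsilon_0$-optimal policies always had polynomial-size circuits. Merlin could send such a circuit, and Arthur could estimate its value by simulation. In the discounted case, polynomially many steps suffice for constant accuracy. This decides (4) in $\mathsf{MA}$. ∎

### 3.3 Proof of Theorem 3(b)

Given a free game, let the leader first draw a uniform question $i$. It then chooses an answer $\alpha$ and draws a uniform bit $\rho$, ending at $(i,\alpha,\rho)$. Add one unreachable dummy state.

There is one follower for each question $j$ of the second player. It has one first edge for each answer $z$, and all these edges are labelled by the leader's root. From the node for $z$, it has an edge labelled $(i,\alpha,\rho)$ whenever $V(i,j,\alpha,z)$ holds, and one edge labelled by the dummy state. All labels are unpredictable.

If the game has value $1$, then $\mathrm{err}=0$. Using perfect strategies, play all first edges, then the leader, then all second edges.

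Conversely, fix a deterministic schedule. Nothing random happens before the leader draws $i$. So the answers $z_j$ chosen before that moment do not depend on $i$, and the leader's answer is a function $\alpha(i)$. A follower without faults must have chosen $z_j$ before that moment, and must satisfy $V(i,j,\alpha(i),z_j)$. Hence a game of value at most $1-\gamma_1$ gives $\mathrm{err}\ge\gamma_1/2$.

Lemma 5 with $\gamma\le\gamma_1/4$ gives a constant gap at depth $\frac12\log^*N+O(1)$. By Fact B, a polynomial-time estimate within a third of this gap would solve 3SAT in time $2^{\tilde O(\sqrt n)}$, contradicting ETH. ∎

## 4. Hardness of minimization

We prove Theorem 2. Take a quantified Boolean formula in prenex conjunctive normal form, with variables $x_1,\dots,x_n$ in quantifier order and $m$ clauses. Define three kinds of *tests*:

- an *audit* test $(i,x,g)$ for each $i\in[n]$ and bits $x,g$;
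- a *release* test $(i,b)$ for each $i\in[n]$ and bit $b$;
- a *clause* test for each clause.

Number the tests $1,\dots,T$, where $T=6n+m$. Let $B$ be a positive integer, fixed below, and put
$$q=2^{-B},\qquad V_t=q^{-(n+1)t},\qquad W=V_T^2/q .$$

For $F\subseteq[T]$, define a lottery $Z_F$. It equals $V_t$ with probability $q^t$ for each $t\in F$. It equals $W$ with the probability $\pi_F$ that makes its mean $V_T$. Otherwise it equals $0$. Since $\sum_tq^t\le1$, we have $0\le\pi_F\le V_T/W\le q^{T+1}$. So the lottery is well defined, and for $s\in[T]$,
$$\Pr[Z_F\ge V_s]\le2q^s,\qquad \Pr[Z_F\ge V_s]\le2q^{s+1}\ \text{ if }s\notin F.\tag{5}$$

We build $n+1$ free arms. Each ends with one of these lotteries, so each is fair.

**Variable arm $i$.** In its first step, the policy chooses a bit $y_i$ and a uniform bit $r_i$ is drawn. In its second step, the policy chooses a bit $b_i$ and the lottery is drawn. The arm *covers* the audit test $(i,y_i,r_i)$, the release test $(i,b_i)$, and every clause satisfied by $x_i=y_i$. Its lottery is $Z_F$, where $F$ is the set of tests it does not cover.

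**The referee arm.** In round $i$ it first sets $x_i$, by choice if the variable is existential and by a coin otherwise. Next, the policy chooses a bit $g$. With probability $1/2$ the referee then jumps to the audit test $(i,x_i,g)$. Otherwise it forgets these bits and continues. After round $n$, it jumps to a uniformly random release or clause test. From test $t$, its last step draws $Z_{\{t\}}$.

**Suppose the formula is true.** Let the referee follow a winning strategy. After $x_i$ is set, play the first step of arm $i$ with $y_i=x_i$, and then choose $g=r_i$. Play no second steps until the referee reaches a test $t$.

If $t$ is an audit or clause test, some variable arm already covers it. If it is a release test $(i,b)$, choose $b_i=b$. Fix all remaining choices, and only then draw the lotteries, which are now independent.

Every $s\in[T]$ is missing from the set $F$ of some arm: the referee if $s\ne t$, and a covering arm if $s=t$. By (5),
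$$\mathrm{OPT}\le\sum_{s=1}^TV_s\,2^{n+1}q^{(n+1)s+1}+W(V_T/W)^2=(2^{n+1}T+1)\,q.\tag{6}$$

**Suppose the formula is false.** Fix a deterministic policy that runs all arms to termination. We exhibit one costly sequence of outcomes by choosing a *target* test $t$ during the run.

Until the target is chosen, set each $r_i=0$, set universal variables by a falsifying strategy, and let the referee continue. Choose the target at the first of the following events.

1. The policy starts the second step of some arm $i$ by choosing $b_i$. The target is the release test $(i,1-b_i)$. From then on, the referee makes no early jump and ends at this test.
2. The policy chooses $g$ in round $i$, and either arm $i$ has not moved or $(y_i,r_i)\ne(x_i,g)$. The referee jumps, and the target is the audit test $(i,x_i,g)$. If $r_i$ has not been drawn, it will be $1-g$.
3. The referee makes its jump after round $n$. Since event 2 never occurred, $y=x$. The target is a clause violated by $x$, and the referee jumps to it.

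In every case, the target is chosen before any lottery outcome. The referee ends at $t$, and no variable arm covers $t$. So we can let every lottery output $V_t$, each with probability $q^t$.

The remaining outcomes consist of at most $3n$ fair coins and at most one uniform choice among at most $T$ tests. Therefore
$$\mathrm{OPT}\ge\frac{8^{-n}}T\,q^{(n+1)t}\,V_t=\frac{8^{-n}}T.\tag{7}$$

The ratio of (7) to (6) is $2^{B-O(n+\log T)}$, while $N\le B\cdot\mathrm{poly}(n,m)$. Take $B$ to be a sufficiently large polynomial in $n+m$, depending on $\eta$. Then the ratio exceeds $2^{2N^{1-\eta}}$. ∎

## 5. An approximation scheme for shallow arms

We prove Theorem 3(a). Assume $1/\varepsilon\ge2$ is a power of two. We obtain error $O(\varepsilon)$ with an absolute constant, so rescaling $\varepsilon$ gives the theorem.

We will use subadditivity:
$$\mathrm{OPT}(I\cup J)\le\mathrm{OPT}(I)+\mathrm{OPT}(J).\tag{8}$$
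It holds because a policy for either part can simulate the other part privately and earn its own share of the utility.

### 5.1 Bounding the total mass

Let $I_y$ be the instance $I$ with each terminal value $v$ replaced by $(v-y)^+$. Let $g_s(y)$ be the optimum of a single arm of $I_y$ started at state $s$. It is computable by backward induction. As a function of $y$, it is convex, nonnegative and nonincreasing, and it vanishes for $y\ge1$. Write $g_i$ for this function at the start state of arm $i$.

Choose the smallest nonnegative multiple $y$ of $\varepsilon$ with $\sum_ig_i(y)\le2\varepsilon^{-2}$. We claim that
$$y+\mathrm{OPT}(I_y)-3\varepsilon\le\mathrm{OPT}(I)\le y+\mathrm{OPT}(I_y).\tag{9}$$
The upper bound and the case $y=0$ are immediate.

If $y>0$, then $\sum_ig_i(y-\varepsilon)>2\varepsilon^{-2}$ and each term is at most $1$. So there are $1/\varepsilon$ disjoint groups of arms, each with $\sum g_i(y-\varepsilon)\ge1/\varepsilon$.

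Any one group can earn $y-2\varepsilon$ on its own. To see this, run its arms in turn with their optimal policies for $I_{y-\varepsilon}$, selecting only values above $y-\varepsilon$, until one is selected. If arm $i$ is run, it is selected with some probability $p_i\ge g_i(y-\varepsilon)$, and it earns at least $(y-\varepsilon)p_i$ in $I$. The total is at least $(y-\varepsilon)(1-e^{-1/\varepsilon})\ge y-2\varepsilon$.

Now take an optimal policy for $I_y$ that selects only values above $y$. Some group contributes at most $\varepsilon$ to its utility. Run the policy with that group simulated. If it selects no real arm, use the real arms of that group as above. This proves (9).

Next pass to $I_{y+\varepsilon}$, which changes the optimum by at most $\varepsilon$. Delete every action whose cost $c$ and next state $s'$ satisfy $c\ge\mathbb E\,g_{s'}(y+\varepsilon)$. By (8), taking such an action is no better than discarding the arm. By backward induction, the deletions change no optimal value.

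Define the *mass* $m(s)$ as the largest probability of reaching a positive terminal value from $s$ using the remaining actions. Replace all states of mass zero by a *dead* terminal state of value zero. Since $g_s(y+\varepsilon)\le m(s)$, every remaining action at $s$ satisfies
$$c\le m(s),\qquad\mathbb E\,m(s')\le m(s).\tag{10}$$
It also satisfies
$$g_s(y)\ge\mathbb E\,g_{s'}(y)-c\ge\mathbb E\big[g_{s'}(y)-g_{s'}(y+\varepsilon)\big]\ge\varepsilon\,\mathbb E\,g_{s'}(y).$$
The last step uses convexity and $g_{s'}(y+1)=0$.

Terminal states of mass $1$ have $g_s(y)\ge\varepsilon$. Induction on depth gives $m(s)\le\varepsilon^{-H-1}g_s(y)$. So the start states have total mass at most
$$M=2\varepsilon^{-H-3}.$$

Insert free dummy steps to make the arms layered. Start states then have height $H$ and positive terminals have height $0$. An action at height $h$ leads to height $h-1$ or to the dead state.

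By (10), under any policy, the expected total mass of visited states at a given height is at most $M$. This gives the following bound.

**Perturbation bound.** Change the actions at one height. Suppose that for each action at a state $s$, the change in cost plus the total variation change in outcome is at most $\rho\,m(s)$. Then OPT changes by at most $\rho M$.

Indeed, optimal continuation values lie in $[0,1]$. So each Bellman inequality of one instance holds in the other with error at most $\rho\,m(s)$. Sum these inequalities along an optimal policy of the other instance.

### 5.2 Reducing to a bounded set of states

Let $K_0$ be the least power of two that is at least $\max(64,M,H/\varepsilon)$, and put
$$K_h=2^{2^{K_{h-1}^2}}.$$
We process heights $h=0,\dots,H$ in order, preserving (10) and the bound $M$ on the expected total starting mass.

After stage $h$, the live states of height at most $h$ in all arms will come from one *catalogue* of at most $K_h$ states. Each catalogue state will have mass at least $1/K_h$, and its data will have denominators at most $K_h$.

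At stage $0$, round terminal values to multiples of $\varepsilon$, keeping their mass $1$. This costs at most $\varepsilon$.

For stage $h\ge1$, write
$$K=K_{h-1},\qquad S=2^{(K^5+1)^{K+1}},\qquad\delta=S^{-6}.$$
Divide the cost and the transition probabilities of each height-$h$ action by the mass of its state. This gives a vector $(\bar c,(r_t)_t)$, where $t$ ranges over the catalogue. By (10), $\bar c\le1$ and $\sum_tr_t\le K$. We make three changes.

1. Round every coordinate down to a multiple of $K^{-4}$, sending lost probability to the dead state. The error is at most $(K+1)K^{-4}M$. Call the set of rounded vectors of a state its *shape*. There are at most $S$ shapes, each with at most $S$ actions. A state is determined by its shape and its mass.
2. If a state has mass at least $\delta$, keep its shape and round its mass down to a multiple of $\delta^2$. The error is at most $(K+1)\delta M$.
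3. If a state has mass $m<\delta$, replace it by a lottery that is resolved on arrival. With probability $m/\delta$, the arm enters the state with the same shape and mass $\delta$. Otherwise it dies. The new state is valid because $\delta K\le1$. Expected mass is preserved.

The new catalogue has at most $K+S\delta^{-2}\le S^{14}\le K_h$ states, and it satisfies the mass and denominator bounds. Changes 1 and 2 have error $O(1/K)$.

**Lemma 6.** Change 3 also has error $O(1/K)$.

*Proof.* Consider the instances before and after the change. Call the replaced states, and the states produced by their lotteries, *small*. We may let the policy see which original state a lottery came from, since this does not affect the optimum.

First Poissonize the small states in both instances. An action $(\bar c,(r_t))$ at a small state of mass $m$ now costs $m\bar c$, kills the arm, and creates an independent Poisson($mr_t$) number of new arms at each state $t$. Both (8) and the perturbation bound remain valid for such actions.

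The total variation distance between Bernoulli($u$) and Poisson($u$) is at most $u^2$. So each outcome distribution changes by at most $(mK)^2\le\delta K^2m$, and each optimum changes by at most $\delta K^2M$.

We can now generate these outcomes from one marked Poisson process on $[0,\infty)$ for each pair of a shape and an action. Using that action on a small state of mass $m$ reveals the next interval of length $m$. Its points are the new arms.

Call either instance *virtual* and the other *real*. We simulate an optimal virtual policy in the real instance. Put $\nu=S^{-2}$. Give the real instance a reserve of $2\nu/\delta$ small arms of mass $\delta$ for each shape. An arm is worth at most its mass, so by (8) the reserve raises the optimum by at most $2\nu S=2/S$.

Copy all moves at states that are not small, and copy the final selection. When an arm arrives at a small state, one instance receives mass $m$ of its shape, and the other receives mass $\delta\cdot\mathrm{Bernoulli}(m/\delta)$. If the lottery is on the virtual side, the simulator draws it privately.

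Both instances use the same Poisson processes. When the virtual policy advances a process, the real policy spends small states of that shape until it has advanced at least as far. Points beyond the virtual position stay hidden from the virtual policy, so the virtual run has the correct law.

Each real position exceeds the corresponding virtual position by at most $\delta$. So the extra cost is at most $S^2\delta$. For each shape, the real policy spends at most $S\delta<\nu$ more mass than the virtual policy. It therefore cannot run out while the two totals of arrived mass for that shape differ by at most $\nu$.

For each shape, this difference is a martingale. An arrival of mass $m$ contributes variance at most $\delta m$, so the variances sum to at most $\delta M$ over all shapes. By the maximal inequality for martingales, some difference ever exceeds $\nu$ in absolute value with probability at most $\delta M/\nu^2\le1/S$. In that event the real policy stops, forfeiting future utility of at most $1$.

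All these errors are $O(1/K)$. The argument applies in both directions. ∎

### 5.3 Computing the value

The $H$ stages have total error $O(H/K_0)=O(\varepsilon)$. Afterwards, each arm starts independently at a random catalogue state or at the dead state.

The expected number of live arms is at most $MK_H$. By Markov's inequality, ignoring outcomes with more than $MK_H/\varepsilon$ live arms costs at most $\varepsilon$.

Describe each remaining outcome by the number of arms at each catalogue state. There are $2^{\mathrm{poly}(K_H)}$ such count vectors. Compute their probabilities by dynamic programming over the arms, and their optimal values by backward induction. By (9), $y$ plus the probability-weighted sum of these values is within $O(\varepsilon)$ of $\mathrm{OPT}(I)$.

The running time is $2^{\mathrm{poly}(K_H)}\mathrm{poly}(N)$. The numbers $a_h=2K_h^2$ satisfy $a_h\le2^{2^{a_{h-1}}}$, which gives the stated tower $f$. For fixed $\varepsilon$ and $H\le c\log^*N$,
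$$\log^*f\le(2c+o(1))\log^*N .$$
If $c<1/2$, then $f\le N$ for large $N$. ∎

## 6. Limitations

The constant $\varepsilon_0$ is very small, and I have not optimized it. The best polynomial-time approximation ratio for maximization remains open: Theorem 1 shows only that it is bounded away from $1$. Theorem 3(a) gives an additive estimate of the value, so it does not subsume the multiplicative schemes known for nonobligatory inspection.
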